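\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ds}{(-\Delta)^s}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\allowdisplaybreaks

\title{The Faber-Krahn inequality for higher-order fractional Laplacians in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that balls uniquely minimize the first Dirichlet eigenvalue of~$\Ds$ among subsets of~$\R^n$ of given measure, for every real~$s>1$ and every~$n\geq 2s+1$. Nothing is assumed about the boundary or about the sign of the eigenfunction. The same holds in every dimension when~$s$ is close to~$1$. For this second result we introduce a rearrangement of nonnegative functions which lowers the energy of every order~$s\in(1,2]$.
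\end{abstract}

\maketitle

\section{Introduction}

For~$s>0$, the operator~$\Ds$ is the Fourier multiplier with symbol~$|\xi|^{2s}$. Its energy is
\[
\cE_s(u)=\int_{\R^n}|\xi|^{2s}\,|\cF u(\xi)|^2\;d\xi .
\]
Given a measurable~$\Omega\subset\R^n$ with~$0<|\Omega|<\infty$, let~$\cH^s_0(\Omega)$ be the space of functions in~$H^s(\R^n)$ which vanish almost everywhere outside~$\Omega$, and set
\[
\lambda_{s,q}(\Omega)=\inf_{0\neq u\in\cH^s_0(\Omega)}\frac{\cE_s(u)}{\|u\|_q^2}.
\]
For~$q=2$ this is the first Dirichlet eigenvalue of~$\Ds$. The \textit{Faber-Krahn inequality} is the assertion that
\begin{equation}\label{FK}
\lambda_{s,q}(\Omega)\geq\lambda_{s,q}(B)\qquad\text{if $B$ is a ball with }|B|=|\Omega|.
\end{equation}
When~$s\leq1$ it follows from the spherical decreasing rearrangement. When~$s>1$ that rearrangement can raise the energy, and first eigenfunctions can change sign.

For~$s=q=2$, inequality~\eqref{FK} is Rayleigh's conjecture on the clamped plate. Szeg\H o~\cite{szego} proved it for domains whose first eigenfunction has one sign. Nadirashvili~\cite{nad} settled the case~$n=2$, and Ashbaugh and Benguria~\cite{ab} the cases~$n=2,3$. Recent preprints treat~$n=4,5$ (Suragan~\cite{sur}; Dai, Sun, and Zhang~\cite{dsz1}) and~$n\geq6$ (Dai, Sun, and Zhang~\cite{dsz2}). They rest on pointwise identities for the Hessian and on the explicit eigenfunction of the ball. Still for~$s=2$, Bucur and Laugesen~\cite{bl} proved~\eqref{FK} in the plane for every~$q$, and conjectured it for~$n\geq3$ and every subcritical~$q$.

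Much less is known for the other orders. Abatangelo and Jarohs~\cite{aj} showed that the polarization and P\'olya-Szeg\H o inequalities fail for~$s\in(1,3/2)$, and that the first eigenfunction of two disjoint balls changes sign for~$s\in(1,2)$. They nevertheless obtained~\eqref{FK} for~$q=2$ and all~$s>1$ in dimension~$n=1$. We are not aware of an earlier proof of~\eqref{FK} for any~$n\geq2$ and~$s\in(1,\infty)\setminus\{2\}$, even for integer~$s$.

In this paper we prove the following.
\begin{itemize}
\item Inequality~\eqref{FK} holds whenever
\[
s>1,\qquad n\geq 2s+1,\qquad 1\leq q<\frac{2n}{n-2s},
\]
and only balls give equality, see Theorem~\ref{thm:main}. This is our main result. It covers the polyharmonic operator~$(-\Delta)^m$ in every dimension~$n>2m$, and the whole range~$s\in(1,2]$ for~$n\geq5$.
\item For~$s\in(1,2]$ and every~$n\geq2$, a P\'olya-Szeg\H o inequality holds for nonnegative functions once the rearrangement is suitably changed, see Theorem~\ref{thm:PS}. As a consequence, Szeg\H o's theorem extends to all these orders, see Theorem~\ref{thm:szego}.
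\item There is~$s_0>1$ such that~\eqref{FK} holds for~$q=2$, every~$s\in(1,s_0]$, and every~$n\geq2$. Again there is no sign assumption, and only balls give equality, see Theorem~\ref{thm:near1}.
\end{itemize}
We do not reach all pairs~$(n,s)$. For the eigenvalue of a general set, the cases with~$2\leq n<2s+1$, $s>s_0$, and~$s\neq2$ remain open.

For the main result we take a function which is optimal among all sets, and deform it by one and the same M\"obius map on each sphere~$\{|x|=r\}$. These deformations are parametrized by hyperbolic space. The~$L^q$ integral and the measure of the support are harmonic in the parameter. The energy turns out to be strictly superharmonic, unless the function is radial. For a suitable origin, this contradicts optimality.

Several ingredients have precedents. Summing second variations along the conformal fields of a sphere is a device of Lawson and Simons~\cite{ls}, used for harmonic maps by Xin~\cite{xin}. The choice of the origin is a balancing argument in the spirit of Hersch~\cite{hersch}. Ignat, Nahon, and Nguyen~\cite{inn} used spherical harmonics, in a different way, to prove symmetry for fourth-order problems on a fixed ball. Finally, the idea of rearranging at fixed torsional rigidity is due to Kohler-Jobin~\cite{kj}, who applied it to level sets.

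\section{Notation and background}

Throughout, $n\geq2$, $s>1$, and functions are real-valued. We write~$\omega_n$ for the volume of the unit ball, $\Sp$ for the unit sphere, $\cF$ for the unitary Fourier transform, and~$\cE_s(u,v)$ for the bilinear form of~$\cE_s$. The exponent~$q\in[1,\infty)$ is always subcritical, that is,
\[
p:=\frac2q+\frac{2s}n-1>0 .
\]
With~$V(u)=|\{u\neq0\}|$, we define
\begin{equation}\label{Lambda}
\Lambda=\inf\bigg\{\frac{\cE_s(u)\,V(u)^p}{\|u\|_q^2}:\ u\in H^s(\R^n),\ 0<V(u)<\infty\bigg\}
\end{equation}
and call \textit{optimal} any function attaining the infimum. The quotient is invariant under translations, dilations, and multiplication by constants. We say that~$u$ is \textit{normalized} if~$V(u)=\|u\|_q=1$.

If~$V(u)\leq1$, then~$|\cF u|^2\leq(2\pi)^{-n}\|u\|_2^2$. Splitting the frequencies at~$|\xi|=1$ gives
\begin{equation}\label{poincare}
\|u\|_2^2\leq2\,\cE_s(u).
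\end{equation}
Moreover~$H^s(\R^n)\subset L^{r}(\R^n)$ for some~$r>\max\{q,2\}$, so that~$\Lambda>0$.

\subsection{The energy in polar coordinates}
Let~$s<n/2$ and write~$u(r\theta)=r^{s-n/2}w(\log r,\theta)$, with~$r>0$ and~$\theta\in\Sp$. Let~$\widehat w_\ell(\tau)$ be the Fourier transform of~$w$ in the first variable, projected on the spherical harmonics of degree~$\ell$. Then
\begin{equation}\label{mellin}
\cE_s(u)=\sum_{\ell\geq0}\int_\R\gamma_\ell(\tau)\,\|\widehat w_\ell(\tau)\|^2_{L^2(\Sp)}\;d\tau,
\qquad
\gamma_\ell(\tau)=4^s\left|\frac{\Gamma\big(\frac{\ell+n/2+s+i\tau}2\big)}{\Gamma\big(\frac{\ell+n/2-s+i\tau}2\big)}\right|^2 .
\end{equation}
This diagonalization is classical, see~\cite{yaf}. For~$u\in C^\infty_c(\R^n\setminus\{0\})$ it follows from Plancherel's theorem in~$\log r$ and from the formula
\[
\cF\big[r^{z-n/2}Y(\theta)\big]=i^{-\ell}\,2^z\,\frac{\Gamma\big(\frac{\ell+n/2+z}2\big)}{\Gamma\big(\frac{\ell+n/2-z}2\big)}\,r^{-z-n/2}Y(\theta),\qquad z=s+i\tau,
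\]
valid for spherical harmonics~$Y$ of degree~$\ell$, see~\cite[Chapter IV, Theorem 4.1]{sw}. It extends to~$H^s(\R^n)$, in which~$C^\infty_c(\R^n\setminus\{0\})$ is dense for~$s<n/2$. By Stirling's formula,
\begin{equation}\label{stirling}
C^{-1}\gamma_\ell(\tau)\leq(1+\ell)^{2s}+|\tau|^{2s}\leq C\gamma_\ell(\tau).
\end{equation}

\subsection{M\"obius maps}\label{sub:mobius}
We refer to~\cite{ahl} for the following facts. Let~$\Hy$ be the unit ball with the metric~$4|db|^2/(1-|b|^2)^2$, and let~$\Delta_\Hy$ be its Laplacian. The isometries of~$\Hy$ extend to conformal maps of~$\Sp$, and those fixing the origin are the orthogonal maps. If~$g$ is an isometry with~$g(0)=b$, then
\begin{equation}\label{poisson}
\int_\Sp f(g\theta)\;d\theta=\int_\Sp f(\theta)\,\mathcal P(b,\theta)\;d\theta,
\qquad
\mathcal P(b,\theta)=\bigg(\frac{1-|b|^2}{|\theta-b|^2}\bigg)^{n-1}.
\end{equation}
The kernel satisfies~$\Delta_\Hy\mathcal P(\cdot,\theta)=0$ and~$\nabla_b\mathcal P(0,\theta)=2(n-1)\theta$.

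The hyperbolic translations~$h^i_t$ along the~$i$-th axis, at unit speed, act on~$\Sp$ as the flow of~$X_i=e_i-\theta_i\theta$. These fields satisfy~$\sum_i(X_if)^2=|\nabla_\Sp f|^2$ and~$\sum_iX_i^2=\Delta_\Sp$.

\section{Optimal functions}

\begin{proposition}\label{prop:exist}
An optimal function exists.
\end{proposition}
\begin{proof}
We use concentration-compactness. Let~$(u_k)$ be a normalized minimizing sequence. By~\eqref{poincare} it is bounded in~$H^s(\R^n)$. Suppose that all sequences of translates tended weakly to zero. Then Lions' lemma~\cite[Lemma I.1]{lions} would give~$u_k\to0$ in~$L^{2+2/n}$. Since~$V(u_k)=1$, we would have~$u_k\to0$ in~$L^1$, and so in~$L^q$ by interpolation, which is false. After translating and extracting a subsequence, we may therefore assume that~$u_k\to u\neq0$ weakly in~$H^s$, in~$L^q_{\rm loc}$, and almost everywhere. The numbers
\[
e=\cE_s(u)/\Lambda,\qquad v=V(u),\qquad a=\|u\|_q^q
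\]
lie in~$(0,1]$. By~\eqref{Lambda} we have~$a\leq(ev^p)^{q/2}$. Moreover~$\cE_s(u_k-u)\to(1-e)\Lambda$.

Take~$\chi\in C^\infty_c(B_2)$ with~$0\leq\chi\leq1$ and~$\chi=1$ in~$B_1$. Set~$\eta_R=1-\chi(\cdot/R)$ for~$R\geq1$. The bound~$\big||\xi|^s-|\zeta|^s\big|\leq C(|\xi-\zeta|\,|\zeta|^{s-1}+|\xi-\zeta|^s)$ and Young's inequality control the commutator of~$(-\Delta)^{s/2}$ with~$\eta_R$, and give
\[
\cE_s(\eta_Rf)^{1/2}\leq\cE_s(f)^{1/2}+CR^{-1}\|f\|_{H^s}.
\]
We use this with~$f=u_k-u$, and note that~$\eta_Ru\to0$ in~$H^s$ as~$R\to\infty$. Letting first~$k\to\infty$ and then~$R\to\infty$, we find
\[
\limsup\cE_s(\eta_Ru_k)\leq(1-e)\Lambda,\qquad
\limsup V(\eta_Ru_k)\leq1-v,\qquad
\liminf\|\eta_Ru_k\|_q^q\geq1-a,
\]
where the second bound is Fatou's lemma in~$B_R$. Hence~$1-a\leq\big((1-e)(1-v)^p\big)^{q/2}$.

Put~$x=(ev^p)^{1/(1+p)}$ and~$y=\big((1-e)(1-v)^p\big)^{1/(1+p)}$. We have shown that
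\[
a\leq x^\beta,\qquad 1-a\leq y^\beta,\qquad\text{where }\beta=\frac{q(1+p)}2=1+\frac{qs}n>1 .
\]
On the other hand~$x+y\leq1$, by the inequality of arithmetic and geometric means. As~$x>0$, this forces~$x=1$ and~$y=0$. So~$e=v=a=1$, and~$u$ is optimal.
\end{proof}

\begin{lemma}\label{lem:reduction}
Suppose that, for every optimal~$u$, the set~$\{u\neq0\}$ is a ball up to a null set. Then~\eqref{FK} holds, with equality if and only if~$\Omega$ is a ball up to a null set.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:exist} and scaling, $\lambda_{s,q}(B)|B|^p=\Lambda\leq\lambda_{s,q}(\Omega)|\Omega|^p$.

The embedding~$\cH^s_0(\Omega)\subset L^q$ is compact, by Rellich's theorem in~$B_R$ and H\"older's inequality in~$\Omega\setminus B_R$. So~$\lambda_{s,q}(\Omega)$ is attained by some~$u$. If equality holds in~\eqref{FK}, then~$u$ is optimal and~$V(u)=|\Omega|$. Thus~$\Omega$ and~$\{u\neq0\}$ differ by a null set.
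\end{proof}

\section{Radial symmetry}

In this section and in the next one, $n\geq2s+1$.

\begin{definition}
For~$u:\R^n\to\R$ and an isometry~$g$ of~$\Hy$, we set
\[
u_g(r\theta)=u(r\,g\theta),\qquad r>0,\ \theta\in\Sp .
\]
\end{definition}

Note that~$(u_g)_h=u_{gh}$. Composition with~$g$ is bounded on~$L^2(\Sp)$ and on~$H^s(\Sp)$. By~\eqref{mellin} and~\eqref{stirling}, the map~$u\mapsto u_g$ is therefore bounded on~$H^s(\R^n)$, locally uniformly in~$g$.

For~$\ell\geq1$ define
\begin{equation}\label{dl}
d_\ell(\tau)=\ell(\ell+n-2)\bigg[\gamma_\ell(\tau)-\frac{\ell\,\gamma_{\ell+1}(\tau)+(\ell+n-2)\,\gamma_{\ell-1}(\tau)}{2\ell+n-2}\bigg].
\end{equation}
In Appendix~\ref{app} we prove that~$d_\ell(\tau)>0$. This is the only step which needs more than~$n>2s$. It follows that the quadratic form
\[
\cD(u)=\sum_{\ell\geq1}\int_\R\min\{d_\ell(\tau),\gamma_\ell(\tau)\}\,\|\widehat w_\ell(\tau)\|^2_{L^2(\Sp)}\;d\tau
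\]
is nonnegative and vanishes only on radial functions. It is also continuous on~$H^s(\R^n)$ and invariant under orthogonal maps.

\begin{lemma}\label{lem:trace}
For~$u\in C^\infty_c(\R^n\setminus\{0\})$,
\[
\sum_{i=1}^n\frac{d^2}{dt^2}\Big|_{t=0}\cE_s\big(u_{h^i_t}\big)=-2\sum_{\ell\geq1}\int_\R d_\ell(\tau)\,\|\widehat w_\ell(\tau)\|^2_{L^2(\Sp)}\;d\tau\leq-2\cD(u).
\]
\end{lemma}
\begin{proof}
Let the~$X_i$ act on the angular variable. The left-hand side equals
\begin{equation}\label{second}
2\sum_i\cE_s(X_iu)+2\cE_s(\Delta_\Sp u,u).
\end{equation}
Let~$Y$ be a homogeneous harmonic polynomial of degree~$\ell\geq1$ with~$\|Y\|_{L^2(\Sp)}=1$, and put~$\mu=\ell(\ell+n-2)$. On the sphere we have~$X_iY=\partial_iY-\ell\theta_iY$. Since~$x_iY-|x|^2\partial_iY/(2\ell+n-2)$ is harmonic, we can write
\[
X_iY=Y_i^++Y_i^-,\qquad Y_i^-=\frac{\ell+n-2}{2\ell+n-2}\,\partial_iY,
\]
where~$Y_i^\pm$ is a spherical harmonic of degree~$\ell\pm1$. In~$L^2(\Sp)$ we have~$\sum_i\|X_iY\|^2=\mu$ and~$\sum_i\|\partial_iY\|^2=\mu+\ell^2=\ell(2\ell+n-2)$. Hence
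\[
\sum_i\|Y_i^-\|^2=\mu\,\frac{\ell+n-2}{2\ell+n-2},\qquad
\sum_i\|Y_i^+\|^2=\mu\,\frac{\ell}{2\ell+n-2}.
\]
Now insert~\eqref{mellin} in~\eqref{second}. For each~$\tau$ we obtain a rotation invariant quadratic form on functions on~$\Sp$. By Schur's lemma it has no cross terms between different degrees. By the last two identities, its value at~$Y$ is~$-2d_\ell(\tau)$. It vanishes on constants.
\end{proof}

\begin{proposition}\label{prop:super}
Let~$u\in H^s(\R^n)$. For~$b\in\Hy$ set~$E(b)=\cE_s(u_g)$ and~$D(b)=\cD(u_g)$, where~$g$ is any isometry with~$g(0)=b$. Then~$E$ and~$D$ are continuous, and
\[
\Delta_\Hy E\leq-2D\qquad\text{in the sense of distributions.}
\]
\end{proposition}
\begin{proof}
Two choices of~$g$ differ by an orthogonal map on the right, so~$E$ and~$D$ are well defined. Let first~$u\in C^\infty_c(\R^n\setminus\{0\})$, so that~$E$ is smooth. The curves~$t\mapsto gh^i_t(0)$ are geodesics through~$b$ with orthonormal velocities. Thus
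\[
\Delta_\Hy E(b)=\sum_i\frac{d^2}{dt^2}\Big|_{t=0}\cE_s\big((u_g)_{h^i_t}\big)\leq-2D(b)
\]
by Lemma~\ref{lem:trace} applied to~$u_g$. A general~$u$ is a limit in~$H^s$ of such functions. Along the approximation, $E$ and~$D$ converge locally uniformly.
\end{proof}

\begin{theorem}\label{thm:radial}
Every optimal function is radial about some point.
\end{theorem}
\begin{proof}
Let~$u$ be optimal and normalized. The function
\[
a\longmapsto\int_{\R^n}\big(|x-a|-|x|\big)\,|u(x)|^q\;dx
\]
is of class~$C^1$. By dominated convergence it is asymptotic to~$|a|$ at infinity, so it has a minimum point. We move the origin there, and obtain
\begin{equation}\label{balance}
\int_{\R^n}\frac{x}{|x|}\,|u(x)|^q\;dx=0 .
\end{equation}
By~\eqref{poisson}, the functions of~$b=g(0)$ given by
\[
N(b)=\|u_g\|_q^q=\int_{\R^n}|u|^q\,\mathcal P\Big(b,\frac x{|x|}\Big)\,dx,
\qquad
M(b)=V(u_g)=\int_{\{u\neq0\}}\mathcal P\Big(b,\frac x{|x|}\Big)\,dx
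\]
are positive and harmonic in~$\Hy$. They satisfy~$N(0)=M(0)=1$, and~\eqref{balance} says that~$\nabla N(0)=0$. The chain rule then gives
\[
\Delta_\Hy\big(N^{2/q}M^{-p}\big)(0)=p(p+1)\,|\nabla M(0)|_\Hy^2\geq0 .
\]
Consider~$\Psi=E-\Lambda N^{2/q}M^{-p}$. By~\eqref{Lambda} we have~$\Psi\geq0$ in~$\Hy$, and~$\Psi(0)=0$.

Suppose that~$u$ is not radial. Then~$D(0)>0$. By Proposition~\ref{prop:super} and continuity, $\Delta_\Hy\Psi\leq-D(0)<0$ in a neighbourhood of the origin. A continuous function with this property has no interior minimum, a contradiction.
\end{proof}

\section{The Faber-Krahn inequality in dimension $n\geq2s+1$}

A radial function may still be supported on a union of annuli. To exclude this we use the Weyl integrals
\[
I^\alpha h(t)=\frac1{\Gamma(\alpha)}\int_t^\infty(\tau-t)^{\alpha-1}h(\tau)\;d\tau,\qquad t>0,
\]
which satisfy~$I^\alpha I^\beta=I^{\alpha+\beta}$. Let~$\mathcal L=L^2\big((0,\infty),t^{n/2+s-1}dt\big)$. As~$s<n/2$, the Cauchy-Schwarz inequality gives
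\begin{equation}\label{tail}
\int_a^\infty|h(t)|\,t^{s-1}\;dt\leq C_a\|h\|_{\mathcal L}\qquad\text{for every }a>0 .
\end{equation}
The next lemma is a form of the classical Sonine formula.

\begin{lemma}\label{lem:weyl}
The relation~$u(x)=I^sh(|x|^2)$ is a bijection between~$\mathcal L$ and the space of radial functions~$u\in L^{2n/(n-2s)}(\R^n)$ with~$\cE_s(u)<\infty$. Moreover~$\cE_s(u)=2^{2s-1}n\omega_n\|h\|_{\mathcal L}^2$.
\end{lemma}
\begin{proof}
For~$a>0$, the function~$h_a(t)=a^se^{-at}$ corresponds to~$u_a(x)=e^{-a|x|^2}$. A direct computation gives
\[
\cE_s(u_a,u_b)=2^{2s-1}n\omega_n\,\Gamma\Big(\frac n2+s\Big)\frac{(ab)^s}{(a+b)^{n/2+s}}=2^{2s-1}n\omega_n\langle h_a,h_b\rangle_{\mathcal L}.
\]
By uniqueness of the Laplace transform, both families span dense subspaces. The relation between~$u$ and~$h$ passes to the limit, by~\eqref{tail} and the Sobolev inequality.
\end{proof}

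\begin{lemma}\label{lem:gaps}
Let~$h\in\mathcal L$, $U=I^sh$, and~$S=\{t>0:U(t)\neq0\}$. Put~$L(t,\tau)=|S\cap(t,\tau)|$. Then, for almost every~$t>0$,
\[
|U(t)|\leq\frac1{\Gamma(s)}\int_{S\cap(t,\infty)}L(t,\tau)^{s-1}\,|h(\tau)|\;d\tau .
\]
\end{lemma}
\begin{proof}
The set~$S$ is open, because~$U$ is continuous. Write~$s=m+\sigma$, with~$m\geq1$ an integer and~$\sigma\in(0,1]$. For~$0\leq j\leq m$, the function~$I^{s-j}h=(-1)^jU^{(j)}$ vanishes almost everywhere outside~$S$. Put~$\phi=I^\sigma h$. By~\eqref{tail}, both~$h$ and~$\phi$ lie in~$L^1(a,\infty)$ for all~$a>0$.

Let~$\pi_\eps$ be the probability measure on~$(0,\infty)$ with Laplace transform~$e^{-\eps z^\sigma}$, and set~$\Pi_\eps f(t)=\int f(t+y)\,d\pi_\eps(y)$. This is a positive, strongly continuous semigroup on~$L^1(a,\infty)$, and~$I^\sigma=\int_0^\infty\Pi_\eps\,d\eps$. With~$f_\eps=\eps^{-1}\int_0^\eps\Pi_\delta f\,d\delta$, we thus have
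\[
I^\sigma f-\Pi_\eps I^\sigma f=I^\sigma(f-\Pi_\eps f)=\eps f_\eps .
\]
In particular~$\phi=\Pi_\eps\phi+\eps h_\eps$. As~$\phi$ vanishes outside~$S$, it follows that
\[
|\phi|-\Pi_\eps|\phi|\leq\eps\,|h_\eps|\,\1_S .
\]
Applying~$I^\sigma$ gives~$|\phi|_\eps\leq I^\sigma(|h_\eps|\1_S)$. The operator~$I^\sigma$ is continuous from~$L^1(a,\infty)$ to~$L^1_{\rm loc}$, so in the limit~$|\phi|\leq I^\sigma(|h|\1_S)$. Since~$L(t,\tau)\leq\tau-t$ and~$\sigma\leq1$, this proves the case~$\alpha=\sigma$ of
\[
|I^\alpha h(t)|\leq\frac1{\Gamma(\alpha)}\int_{S\cap(t,\infty)}L(t,\tau)^{\alpha-1}\,|h(\tau)|\;d\tau .
\]
To pass from~$\alpha$ to~$\alpha+1\leq s$, use Fubini's theorem together with
\[
|I^{\alpha+1}h(t)|\leq\int_{S\cap(t,\infty)}|I^\alpha h|,
\qquad
\int_{S\cap(t,\tau)}L(y,\tau)^{\alpha-1}\;dy=\frac{L(t,\tau)^\alpha}\alpha .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:ball}
If~$u$ is radial and optimal, then~$\{u\neq0\}$ is a ball up to a null set.
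\end{proposition}
\begin{proof}
Let~$h$, $U$, and~$S$ be as in the two lemmas above. Define~$\Theta$ by
\[
\Theta(t)^{n/2}=\frac n2\int_{S\cap(0,t)}\tau^{n/2-1}\;d\tau,
\]
and put~$R^2=\Theta(\infty)$, so that~$|B_R|=V(u)$. The map~$\Theta$ sends~$S$ injectively onto a subset of~$(0,R^2)$ of full measure, and it preserves the measure~$t^{n/2-1}dt$. Moreover~$\Theta(t)\leq t$, and so~$\Theta'=(t/\Theta)^{n/2-1}\geq1$ in~$S$. In particular~$\Theta(\tau)-\Theta(t)\geq L(t,\tau)$.

Define~$\tilde h(\Theta(t))=|h(t)|$ for~$t\in S$, and~$\tilde h=0$ outside~$\Theta(S)$. Then
\begin{equation}\label{compress}
\|\tilde h\|_{\mathcal L}^2=\int_Sh(t)^2\,\Theta(t)^s\,t^{n/2-1}\;dt\leq\|h\|_{\mathcal L}^2 .
\end{equation}
By Lemma~\ref{lem:gaps}, for almost every~$t\in S$,
\[
I^s\tilde h(\Theta(t))=\frac1{\Gamma(s)}\int_{S\cap(t,\infty)}\big(\Theta(\tau)-\Theta(t)\big)^{s-1}|h(\tau)|\,\Theta'(\tau)\;d\tau\geq|U(t)| .
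\]
So~$\tilde u(x)=I^s\tilde h(|x|^2)$ belongs to~$\cH^s_0(B_R)$ and satisfies~$\|\tilde u\|_q\geq\|u\|_q$.

As~$u$ is optimal, equality must hold in~\eqref{compress}. Hence~$\Theta(t)=t$ for almost every~$t$ with~$h(t)\neq0$. Let~$t_0$ be the essential supremum of~$\{h\neq0\}$. Then~$t_0\leq R^2$ and~$\Theta(t_0)=t_0$, which means that~$S$ has full measure in~$(0,t_0)$. Finally, $U=0$ in~$[t_0,\infty)$.
\end{proof}

\begin{theorem}\label{thm:main}
Let~$s>1$, $n\geq2s+1$, and~$1\leq q<2n/(n-2s)$. Let~$\Omega\subset\R^n$ be measurable with~$0<|\Omega|<\infty$, and let~$B$ be a ball with~$|B|=|\Omega|$. Then
\[
\lambda_{s,q}(\Omega)\geq\lambda_{s,q}(B).
\]
Equality holds if and only if~$\Omega$ is a ball up to a null set.
\end{theorem}
\begin{proof}
Combine Theorem~\ref{thm:radial}, Proposition~\ref{prop:ball}, and Lemma~\ref{lem:reduction}.
\end{proof}

\begin{remark}
For open~$\Omega$, the closure of~$C^\infty_c(\Omega)$ in~$H^s(\R^n)$ is contained in~$\cH^s_0(\Omega)$, and the two spaces agree for a ball. So the inequality also holds if the Dirichlet condition is defined through that closure.
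\end{remark}

\section{A P\'olya-Szeg\H o inequality for $s\in(1,2]$}

From now on~$n\geq2$ is arbitrary and~$q=2$. The spherical decreasing rearrangement writes a function as a superposition of characteristic functions. Here we use torsion functions in their place.

\subsection{Torsion functions}
For an open set~$A$ of finite measure, let~$w_A\in H^1_0(A)$ solve~$-\Delta w_A=n$ in~$A$, and put~$T(A)=\int w_A$. Let~$A^\#=B_\rho$ be the centred ball with~$T(A^\#)=T(A)$. Explicitly,
\[
w_{A^\#}=\frac12\big(\rho^2-|x|^2\big)_+,\qquad T(A)=\frac{\omega_n}{n+2}\,\rho^{n+2}.
\]
The Saint-Venant inequality states that~$|A^\#|\leq|A|$, and that equality forces~$A$ to be a ball up to a null set, see~\cite{bdv}.

\begin{lemma}\label{lem:torsion}
Let~$A$ and~$A'$ be bounded open sets, and let~$A^\#=B_\rho$.
\begin{enumerate}
\item[(i)] $\int\nabla w_A\cdot\nabla w_{A'}\leq n\min\{T(A),T(A')\}$, with equality if one set contains the other.
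\item[(ii)] $\int w_A\,w_{A'}\leq\int w_{A^\#}\,w_{(A')^\#}$.
\item[(iii)] The function~$R=(|\nabla w_A|^2+2w_A)^{1/2}$ is subharmonic in~$A$, and~$\int_AR\geq\omega_n\rho^{n+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The zero extension of~$w_A$ satisfies~$-\Delta w_A\leq n$ in~$\R^n$, with equality in~$A$. Test this with~$w_{A'}$, and then exchange the two sets.

(ii) We argue as in Chiti's comparison~\cite{chiti}. By Talenti's estimate~\cite{tal}, the spherical decreasing rearrangement~$w_A^*$ is absolutely continuous in~$r=|x|$ and satisfies~$-\partial_rw_A^*\leq r$. So~$w_{A^\#}-w_A^*$ is nonincreasing for~$r\leq\rho$ and nonpositive for~$r\geq\rho$. It also has integral zero. Hence~$\int w_A^*f\leq\int w_{A^\#}f$ for every radially nonincreasing~$f\geq0$. Use this twice, starting from~$\int w_Aw_{A'}\leq\int w_A^*w_{A'}^*$.

(iii) The function~$R^2$ is the one used by Weinberger~\cite{wein}. With~$Z=D^2w_A+\mathrm{Id}$, we have~$\frac12\nabla R^2=Z\nabla w_A$ and~$\frac12\Delta R^2=|Z|^2$. Therefore
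\[
R\,\Delta R=|Z|^2-R^{-2}|Z\nabla w_A|^2\geq0 .
\]
Next, let~$0\leq v\in C^\infty_c(A)$, and let~$\eps>0$ be a regular value of~$v$. The set
\[
\{(x,y)\in\R^n\times\R^2:\ |y|^2<2(v(x)-\eps)\}
\]
has volume~$2\pi\int(v-\eps)_+$ and perimeter at most~$2\pi\int_A(|\nabla v|^2+2v)^{1/2}$. Apply the isoperimetric inequality in~$\R^{n+2}$, and let~$\eps\to0$ and then~$v\to w_A$ in~$H^1$. The ball of radius~$\rho$ in~$\R^{n+2}$ has volume~$2\pi T(A)$ and perimeter~$2\pi\omega_n\rho^{n+1}$, so the claim follows.
\end{proof}

\subsection{The rearrangement}
Let~$0\leq u\in C^\infty_c(\R^n)$. For~$t\geq0$, let~$u_t$ minimize
\[
\frac12\int|\nabla(v-u)|^2+nt\int v
\]
among nonnegative functions~$v$ in~$H^1_0$ of a large ball, and put~$A_t=\{u_t>0\}$. This is an obstacle problem, for which we use the standard regularity and comparison results~\cite{ks}. We have~$u_0=u$. The function~$u_t$ is nonincreasing in~$t$, vanishes for large~$t$, and does not depend on the ball. It lies in~$C^1\cap H^2$ and satisfies
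\[
\Delta u_t=(\Delta u+nt)\,\1_{A_t}\leq\Delta u+nt .
\]

Let~$t<t'$. For small~$|z|$ we have~$\Delta u(\cdot+z)+nt'\geq\Delta u+nt$, and hence~$u_{t'}(\cdot+z)\leq u_t$ by comparison. Thus~$\overline{A_{t'}}\subset A_t$. Next, the function~$w=(u_t-u_{t'})/(t'-t)\in H^1_0(A_t)$ is nonnegative. It satisfies~$-\Delta w\leq n$ in~$A_t$ and~$-\Delta w=n$ in~$A_{t'}$. So~$w_{A_{t'}}\leq w\leq w_{A_t}$, and taking Riemann sums we obtain
\[
u=\int_0^\infty w_{A_t}\;dt .
\]
The integral converges in~$H^1$ by Lemma~\ref{lem:torsion}(i).

\begin{definition}
For~$0\leq u\in C^\infty_c(\R^n)$ we set~$u^\#=\int_0^\infty w_{A_t^\#}\,dt$.
\end{definition}

Clearly~$\int u^\#=\int u$. Lemma~\ref{lem:torsion}(i) gives~$\int\nabla u^\#\cdot\nabla v^\#\geq\int\nabla u\cdot\nabla v$, with equality when~$u=v$. Together with Lemma~\ref{lem:torsion}(ii), this yields
\begin{equation}\label{contraction}
\|\nabla(u^\#-v^\#)\|_2\leq\|\nabla(u-v)\|_2,\qquad\|u^\#\|_2\geq\|u\|_2 .
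\end{equation}

\begin{lemma}\label{lem:H2}
For~$0\leq u\in C^\infty_c(\R^n)$ we have~$\|\Delta u^\#\|_2\leq\|\Delta u\|_2$.
\end{lemma}
\begin{proof}
Put~$H(t)=\|\Delta u_t\|_2^2$, $T(t)=T(A_t)$, and~$A_t^\#=B_{\rho(t)}$. For~$t<t'$, the function~$\Delta(u_t-u_{t'})$ is constant in~$A_{t'}$. On the other hand, $\Delta u_{t'}$ vanishes outside~$A_{t'}$ and has integral zero. So the two are orthogonal, and
\[
\|\Delta(u_t-u_{t'})\|_2^2=H(t)-H(t').
\]

Fix~$t$ with~$T(t)>0$ at which the monotone functions~$H$, $T$, and~$|A_t|$ are differentiable. Let~$R$ be as in Lemma~\ref{lem:torsion}(iii) for~$A=A_t$. For~$t<t_1<t_2$, the function~$w=(u_{t_1}-u_{t_2})/(t_2-t_1)$ is nonnegative and compactly supported in~$A_t$. Hence~$\int R\,\Delta w\geq0$. Since~$\Delta w=-n$ in~$A_{t_2}$, with~$\Sigma=A_t\setminus A_{t_2}$ this gives
\begin{equation}\label{layer}
n\int_{A_{t_2}}R\leq\int_\Sigma R\,\Delta w\leq\frac{\big(H(t)-H(t_2)\big)^{1/2}}{t_2-t_1}\bigg(\int_\Sigma R^2\bigg)^{1/2}.
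\end{equation}
Let~$v=w_{A_t}-w_{A_{t_2}}$ and~$\delta=T(t)-T(t_2)$. Then~$\|\nabla v\|_2^2=n\delta$ and~$\|v\|_1=\delta$. Nash's inequality gives~$\|v\|_2\leq C\delta^{(n+4)/(2n+4)}$, and this exponent exceeds~$1/2$. Both~$\delta$ and~$|\Sigma|$ are~$O(t_2-t)$. As~$R^2=|\nabla v|^2+2v$ almost everywhere in~$\Sigma$, we get
\[
\int_\Sigma R^2\leq n\delta+2|\Sigma|^{1/2}\|v\|_2=n\delta+o(t_2-t).
\]
Let~$t_1\downarrow t$ and then~$t_2\downarrow t$ in~\eqref{layer}. By Lemma~\ref{lem:torsion}(iii) we find~$|H'|\,|T'|\geq n\omega_n^2\rho^{2n+2}$, that is,
\begin{equation}\label{ode}
|H'|\,|\rho'|\geq n\omega_n\rho^{n+1}\qquad\text{almost everywhere in }\{\rho>0\}.
\end{equation}

Now~$\nabla u^\#=-x\,\phi(|x|)$, where~$\phi(r)=|\{t:\rho(t)>r\}|$ is the inverse of the monotone function~$\rho$. By~\eqref{ode}, $\rho'\neq0$ almost everywhere in~$\{\rho>0\}$, so~$\phi$ is absolutely continuous. Integrating by parts and changing variables, we conclude that
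\begin{align*}
\|\Delta u^\#\|_2^2&=n\omega_n\int_0^\infty(n\phi+r\phi')^2r^{n-1}\;dr=n\omega_n\int_0^\infty(\phi')^2r^{n+1}\;dr\\
&=n\omega_n\int_{\{\rho>0\}}\frac{\rho^{n+1}}{|\rho'|}\;dt\leq\int_0^\infty|H'|\;dt\leq H(0).\qedhere
\end{align*}
\end{proof}

By~\eqref{contraction}, the identity~$\int u^\#=\int u$, and Nash's inequality, the map~$u\mapsto u^\#\in H^1$ extends by continuity to all nonnegative~$u\in H^1\cap L^1$. The extension satisfies~\eqref{contraction}. It also satisfies Lemma~\ref{lem:H2} when~$u\in H^2$. If~$u\in H^1_0(A)$, approximation from~$C^\infty_c(A)$ shows that~$u^\#$ vanishes outside~$A^\#$.

\begin{theorem}\label{thm:PS}
Let~$s\in(1,2]$, let~$A$ be open with~$|A|<\infty$, and let~$u\in H^s(\R^n)\cap H^1_0(A)$ be nonnegative. Then
\[
u^\#\in\cH^s_0(A^\#),\qquad\|u^\#\|_2\geq\|u\|_2,\qquad\cE_s(u^\#)\leq\cE_s(u).
\]
\end{theorem}
\begin{proof}
Only the energy inequality for~$s<2$ remains, and we obtain it by nonlinear interpolation~\cite{tartar}. For~$f\in H^1(\R^n)$ and~$t>0$ let
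\[
K(t,f)=\min_{v\in H^2}\Big\{\|\nabla(f-v)\|_2^2+t\|\Delta v\|_2^2\Big\}=\int_{\R^n}\frac{t|\xi|^4}{1+t|\xi|^2}\,|\cF f|^2\;d\xi .
\]
Then~$\cE_s(f)=c_s\int_0^\infty K(t,f)\,t^{-s}\,dt$, with~$c_s>0$. For~$f=u$ the minimizer is~$v=(1-t\Delta)^{-1}u$, which is nonnegative and integrable. Testing~$K(t,u^\#)$ with~$v^\#$ gives~$K(t,u^\#)\leq K(t,u)$, by~\eqref{contraction} and Lemma~\ref{lem:H2}.
\end{proof}

\begin{theorem}\label{thm:szego}
Let~$n\geq2$ and~$s\in(1,2]$. If~$\lambda_{s,2}(\Omega)$ is attained by a nonnegative function, then~$\lambda_{s,2}(\Omega)\geq\lambda_{s,2}(B)$ for a ball~$B$ with~$|B|=|\Omega|$.
\end{theorem}
\begin{proof}
Let~$u$ be the quasi-continuous representative of that function. Then~$u\in H^1_0(A)$ for every open~$A\supset\{u\neq0\}$, and~$|A|$ can be taken arbitrarily close to~$V(u)\leq|\Omega|$. Apply Theorem~\ref{thm:PS} and the Saint-Venant inequality.
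\end{proof}

\section{The Faber-Krahn inequality for $s$ close to one}

For~$s\leq3/2$, Theorem~\ref{thm:main} covers all~$n\geq4$. So let~$n\in\{2,3\}$, $s\in(1,3/2)$, and~$q=2$, and let~$u$ be a normalized optimal function. In this section, constants do not depend on~$s$ or on~$u$. By~\eqref{poincare} and a fixed test function, $1/2\leq\Lambda\leq C$. We write
\[
\delta_zv(x)=v(x+z)+v(x-z)-2v(x).
\]

\begin{lemma}\label{lem:zygmund}
The function~$u$ is continuous, and there is a constant~$C_0$ such that~$|\delta_zu(x)|\leq C_0|z|^s$ for all~$x,z\in\R^n$.
\end{lemma}
\begin{proof}
Let~$Q(v)=\cE_s(v)-\Lambda\|v\|_2^2$, so that~$Q(u)=0$. Take~$\varphi\in C^\infty_c(B_1)$ with~$\|\varphi\|_{C^2}\leq1$, and set~$\eta=r^s\varphi((x-\cdot)/r)$ with~$r\leq1$. Then~$Q(\eta)\leq Cr^n$. Since~$V(u\pm\eta)\leq1+\omega_nr^n$, \eqref{Lambda} gives~$Q(u\pm\eta)\geq-Cr^n$. Hence~$|Q(u,\eta)|\leq Cr^n$. In terms of~$f=\Ds u-\Lambda u$, this reads
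\begin{equation}\label{besov}
\big\|f*r^{-n}\varphi(\cdot/r)\big\|_\infty\leq Cr^{-s}\qquad\text{for }0<r\leq1 .
\end{equation}
By a partition of unity, \eqref{besov} holds uniformly for~$\varphi$ in any bounded subset of the Schwartz class.

Fix~$j_0\geq1$ such that~$|\xi|^{2s}\geq2\Lambda$ for~$|\xi|\geq2^{j_0-1}$. Take a Littlewood-Paley decomposition~$u=\bar u+\sum_{j\geq j_0}u_j$. Here~$\cF u_j=\psi(2^{-j}\xi)\cF u$, with~$\psi$ smooth and supported in~$\{1/2\leq|\xi|\leq2\}$. We use~\eqref{besov} with~$r=2^{-j}$ and~$\cF\varphi=\psi/(|\xi|^{2s}-2^{-2sj}\Lambda)$, and obtain~$\|u_j\|_\infty\leq C2^{-sj}$. Also~$\|\bar u\|_\infty\leq C\|u\|_2=C$. So the series converges uniformly, and Bernstein's inequality gives
\[
|\delta_zu|\leq C\sum_{j\geq0}2^{-sj}\min\{1,4^j|z|^2\}\leq C_0|z|^s .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:sign}
There is~$s_0\in(1,3/2)$ such that~$u$ does not change sign if~$s\leq s_0$.
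\end{proposition}
\begin{proof}
As~$s<3/2$, the positive and negative parts~$u_\pm$ belong to~$H^s(\R^n)$, see~\cite{bm}. Suppose that both are nontrivial. Up to replacing~$u$ by~$-u$, we have~$0<m:=V(u_-)\leq1/2$. We bound~$\cE_s(u_+,u_-)$ from both sides.

Put~$\beta=\|u_-\|_2^2$. By~\eqref{Lambda},
\[
\cE_s(u_+)\geq\Lambda(1+pm)(1-\beta),\qquad\cE_s(u_-)\geq2^p\Lambda\beta .
\]
Since~$\cE_s(u)=\Lambda$, it follows that
\[
2\cE_s(u_+,u_-)\geq(1-2^{-p})\,\cE_s(u_-)+\Lambda pm(1-\beta).
\]
Here~$p\geq2/3$. If~$\beta>1/2$, then~$\cE_s(u_-)\geq\Lambda m$. In all cases we get
\begin{equation}\label{lower}
\cE_s(u_+,u_-)\geq c\,\big(\cE_s(u_-)+m\big).
\end{equation}

For the upper bound, recall that by Plancherel's theorem
\begin{equation}\label{differences}
\iint\frac{|\delta_zv(x)|^2}{|z|^{n+2s}}\;dx\,dz=\kappa\,\cE_s(v),\qquad\kappa=\int_{\R^n}\frac{(2-2\cos z_1)^2}{|z|^{n+2s}}\;dz\in[c,C].
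\end{equation}
Suppose that~$u(x)<0<u(x+z)$. Then~$u_-(x)\leq\delta_zu_-(x+z)$. Moreover, by Lemma~\ref{lem:zygmund},
\[
u_+(x+z)\leq\delta_zu_+(x)\leq\delta_zu_-(x)+C_0|z|^s .
\]
Consequently, for all~$x$ and~$z$,
\[
u_+(x+z)\,u_-(x)\leq|\delta_zu_-(x)|\,|\delta_zu_-(x+z)|+|\delta_zu_-(x+z)|^2+C_0|z|^su_-(x)\,\1_{\{C_0|z|^s>u_-(x)\}}.
\]
If~$u_-(x)>0$, the integral of the last term against~$|z|^{-n-2s}dz$ equals~$n\omega_nC_0^2/s$. Therefore
\[
J:=\iint\frac{u_+(x+z)\,u_-(x)}{|z|^{n+2s}}\;dx\,dz\leq2\kappa\,\cE_s(u_-)+n\omega_nC_0^2\,m .
\]
Put~$k(z)=\int u_+(x+z)u_-(x)\,dx$. Since~$k(0)=0$,
\[
\int\delta_zu_+\,\delta_zu_-\;dx=k(2z)+k(-2z)-4k(z)-4k(-z).
\]
The bilinear form of~\eqref{differences} now gives~$\kappa\,\cE_s(u_+,u_-)=2(4^s-4)J$. Hence
\[
\cE_s(u_+,u_-)\leq C(s-1)\big(\cE_s(u_-)+m\big),
\]
which contradicts~\eqref{lower} when~$s$ is close to~$1$.
\end{proof}

\begin{theorem}\label{thm:near1}
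There is~$s_0>1$ with the following property. Let~$n\geq2$ and~$s\in(1,s_0]$. Let~$\Omega\subset\R^n$ be measurable with~$0<|\Omega|<\infty$, and let~$B$ be a ball with~$|B|=|\Omega|$. Then~$\lambda_{s,2}(\Omega)\geq\lambda_{s,2}(B)$, with equality if and only if~$\Omega$ is a ball up to a null set.
\end{theorem}
\begin{proof}
Take~$s_0$ from Proposition~\ref{prop:sign}. For~$n\geq4$ apply Theorem~\ref{thm:main}. For~$n=2,3$, let~$u$ be optimal. It is continuous, and we may assume~$u\geq0$. The set~$A=\{u>0\}$ is open and~$u\in H^1_0(A)$. By Theorem~\ref{thm:PS} and optimality, $|A^\#|\geq|A|$. So equality holds in the Saint-Venant inequality, and~$A$ is a ball up to a null set. We conclude by Lemma~\ref{lem:reduction}.
\end{proof}

\appendix

\section{An inequality for the Gamma function}\label{app}

\begin{lemma}
If~$s>1$ and~$n\geq2s+1$, then~$d_\ell(\tau)>0$ for all~$\ell\geq1$ and~$\tau\in\R$.
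\end{lemma}
\begin{proof}
Fix~$\tau$ and define
\[
G_s(\nu)=4^s\left|\frac{\Gamma\big(\frac{\nu+1+s+i\tau}2\big)}{\Gamma\big(\frac{\nu+1-s+i\tau}2\big)}\right|^2,\qquad
P(\nu)=\nu^2+\tau^2-s(s-1),\qquad
\varrho(\nu)=\frac{G_s(\nu)}{P(\nu)\,G_{s-1}(\nu)} .
\]
For~$\nu>s$ these quantities are positive, and~$\Gamma(z+1)=z\Gamma(z)$ gives
\begin{equation}\label{recursion}
G_s(\nu\pm1)=\big((\nu\pm s)^2+\tau^2\big)\,G_{s-1}(\nu).
\end{equation}
With~$\nu=\ell+n/2-1>s$ we have~$\gamma_\ell=G_s(\nu)$ and~$\gamma_{\ell\pm1}=G_s(\nu\pm1)$. By~\eqref{recursion}, the fraction in~\eqref{dl} equals~$\big(\nu^2+\tau^2+s^2-(n-2)s\big)G_{s-1}(\nu)$. Hence
\begin{equation}\label{dl2}
d_\ell(\tau)=\ell(\ell+n-2)\,G_{s-1}(\nu)\,\Big[P(\nu)\big(\varrho(\nu)-1\big)+s(n-2s-1)\Big].
\end{equation}
It remains to show that~$\varrho(\nu)>1$ for~$\nu>s$. Using~\eqref{recursion} again and expanding, we find
\begin{equation}\label{product}
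\varrho(\nu)\,\varrho(\nu+1)=\frac{\big((\nu+s)^2+\tau^2\big)\big((\nu+1-s)^2+\tau^2\big)}{P(\nu)\,P(\nu+1)}=1+\frac{s(s-1)(1+4\tau^2)}{P(\nu)\,P(\nu+1)} .
\end{equation}
The right-hand side is strictly decreasing in~$\nu$, so~$\varrho(\nu)>\varrho(\nu+2)$. By Stirling's formula, $\varrho(\nu+2k)\to1$ as~$k\to\infty$. Thus~$\varrho(\nu)>1$.
\end{proof}

\begin{remark}
By~\eqref{product}, $0<\varrho(\nu)-1=O(\nu^{-4})$ for fixed~$\tau$. So~\eqref{dl2} shows that~$d_\ell(\tau)<0$ for large~$\ell$ when~$n<2s+1$. The condition~$n\geq2s+1$ is therefore the exact range of this argument. This says nothing against the validity of~\eqref{FK} in lower dimensions.
\end{remark}

\end{document}
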